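\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\RS}{RS}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}
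\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Non-displaceable Lagrangians in closed symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed symplectic manifold contains a closed
connected embedded Lagrangian submanifold which meets its image under
every symplectomorphism. In particular it is not Hamiltonian
displaceable, which answers a question raised by Woodward. In
dimension at least four the Lagrangian can also be made to meet every
symplectic image of a given open set. The proof uses microlocal
sheaves on a cotangent bundle from which the manifold is obtained by
reduction. Its main new ingredient is a resolution of a Lagrangian
double point, by seven surgeries, which changes sheaves only by an
object of arbitrarily small torsion order.
\end{abstract}

\maketitle

\tableofcontents

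\section{Introduction}

Let $(X,\omega)$ be a closed connected symplectic manifold of
dimension $2n>0$. A subset of $X$ is called {\em displaceable} when
some Hamiltonian diffeomorphism moves it completely off itself.
Displaceable Lagrangian submanifolds are easy to find, since a small
torus in a Darboux chart is one. The usual way to produce a
non-displaceable one, following Floer \cite{floer}, is to exhibit a
Lagrangian whose holomorphic disks can be controlled and whose Floer
cohomology does not vanish.

This works well when $X$ has enough symmetry. For toric manifolds,
non-displaceable moment fibers were found by Cho-Oh \cite{chooh},
Entov-Polterovich \cite{ep} and Fukaya-Oh-Ohta-Ono \cite{fooo}.
Woodward \cite{wood} extended these results to toric orbifolds by
counting disks in a vector space of which $X$ is a symplectic
quotient. In the introduction to that paper he records as an open
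question whether an arbitrary compact symplectic manifold contains a
non-displaceable Lagrangian at all.

Singular substitutes are known to exist. Entov-Polterovich \cite{ep}
show that every finite collection of Poisson commuting functions has a
non-displaceable fiber. Biran \cite{biran} discovered that the
Lagrangian skeleton of the complement of a hyperplane section is a
{\em barrier}: it meets every sufficiently large symplectic ball. See
Opshtein-Schlenk \cite{os} and Gathercole \cite{gath} for recent work
on such skeleta. The difficulty lies in removing the singularities.
Even a transverse double point is a problem. It can be resolved by
Lagrangian surgery \cite{pol}, but surgery replaces the two sheets by a
mapping cone, and a mapping cone can lose the rigidity of its terms.
Accordingly the invariance of Floer cohomology under surgery proved by
Palmer-Woodward \cite{pw} requires a bounding cochain which is non-zero
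at the double point.

Our main result answers the question affirmatively, and for arbitrary
symplectomorphisms. There is no assumption on $[\omega]$, $c_1(X)$ or
$\pi_1(X)$.

\begin{theorem} \label{main}
Every closed connected symplectic manifold $X$ contains a closed
connected embedded Lagrangian submanifold $L$ such that
$\phi(L) \cap L \neq \emptyset$ for every symplectomorphism $\phi$ of
$X$.
\end{theorem}

\noindent Above dimension two the same construction gives smooth
barriers of arbitrary fineness.

\begin{theorem} \label{fine}
Suppose that $n \ge 2$ and let $U \subset X$ be a non-empty open set.
The Lagrangian $L$ in Theorem \ref{main} can be chosen so that
$\phi(U) \cap L \neq \emptyset$ for every symplectomorphism $\phi$ of
$X$. If $n$ is odd then it can also be chosen orientable.
\end{theorem}

\noindent For $n \ge 2$ the Lagrangian is obtained from a large number
of small immersed spheres by attaching one-handles. For even $n$ it is
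not orientable.

The proof has three parts. First we realize the product of $X$ with a
small ball as the reduction of a coisotropic submanifold in a cotangent
bundle, and study sheaves with microsupport in that submanifold. Each
such sheaf has a {\em shadow} in $X$ and a {\em torsion order}, which
measures its symplectic size. We call a closed subset of $X$ an
{\em $\eps$-barrier} if every sheaf whose shadow avoids it has torsion
order at most $\eps$. This notion is invariant under all
symplectomorphisms, and for small $\eps$ any two $\eps$-barriers
intersect. Secondly, we show that the torsion order of a sheaf is
controlled by its pairings with sheaves on finitely many immersed
Lagrangian spheres. Thirdly, we remove the double points of these
spheres. Each double point is first replaced by seven, and a surgery is
performed at each of the seven. The surgeries are arranged so that the
resulting infinite iterated cone differs from a direct sum of copies of
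the two original sheets only near the double point. This is Theorem
\ref{local}, and it is the only step that requires $n \ge 2$.
Holomorphic curves are not used.

\begin{example} \label{surface}
For $n = 1$ Theorem \ref{main} is elementary. Let $L$ bound a disk of
half the total area. If $\phi(L)$ were disjoint from $L$, then one of
the two closed regions bounded by $L$ would lie in the interior of a
region bounded by $\phi(L)$. This is impossible because all four
regions have the same area.
\end{example}

\begin{example}
Let $X = \R^{2n}/\Z^{2n}$, $n \ge 2$, with a constant symplectic form
whose coefficients are linearly independent over the rationals. Every
closed orientable Lagrangian is null-homologous, and every mod $2$
class of middle dimension has self-intersection zero. Thus $X$ contains
no linear Lagrangian torus and no Lagrangian with non-zero homological
self-intersection. Theorem \ref{main} gives a Lagrangian which is
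displaced by no Hamiltonian diffeomorphism and by no translation.
\end{example}

\begin{example}
By McDuff \cite{mcduff}, any two symplectic embeddings of a closed ball
into $\C P^2$ are Hamiltonian isotopic. Hence by Theorem \ref{fine},
$\C P^2$ contains closed connected embedded Lagrangian surfaces whose
complements have arbitrarily small Gromov width. The barriers of
comparable strength in \cite{biran}, \cite{os} are singular.
\end{example}

Several ideas used here come from earlier work. The sheaf-theoretic
approach to displaceability is due to Tamarkin \cite{tam}, and we use
it in the form developed by Guillermou-Kashiwara-Schapira \cite{gks},
Guillermou-Schapira \cite{gs} and Asano-Ike \cite{ai}. Much finer
microlocal categories have been attached to other symplectic manifolds
by Tamarkin \cite{tam2}, Shende \cite{shende} and Ike-Kuwagaki
\cite{ik}. Our substitute for them combines Shende's use of a
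high-codimension embedding with a presentation by reduction as in
Gotay-Tuynman \cite{gt}. Working above a quotient is also the strategy
of \cite{wood}. The approximation by iterated cones in Section
\ref{gensec} is in the spirit of Guillermou-Viterbo \cite{gv}, and the
argument that two barriers intersect is modeled on the theory of stems
in \cite{ep}.

\section{Sheaves and torsion orders}

In this section we state the results from microlocal sheaf theory that
we use, and draw some formal consequences. The coefficient field is
$\kk = \mathbb{F}_2$. All functors are derived, and we use the dg
enhancement of the derived category when forming cones. Complexes may
be unbounded; for the extension of \cite{ks} to this setting see
\cite{gv}, \cite{kuo}.

\subsection{The Tamarkin category}

Let $N$ be a manifold, $t$ the coordinate on $\R$, and $*$ convolution
in $t$. The {\em Tamarkin category} $\T(N)$ consists of the complexes
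$A$ on $N \times \R$ for which $A * \kk_{t \ge 0} \to A$ is an
isomorphism. The {\em reduced microsupport} of $A$ is the closed set
$$ \RS(A) = \ol{\{ (x,-\xi/\zeta) \ | \ (x,t;\xi,\zeta) \in \MS(A),\
\zeta > 0 \}} \subset T^*N . $$
For $A \in \T(N)$ and $A' \in \T(N')$, we write
$A \boxtimes A' \in \T(N \times N')$ for the exterior product convolved
in $t$. A continuous function $\chi$ on $N$ gives a functor $T_\chi$ of
translation by $t \mapsto t + \chi(x)$. If $\chi \ge 0$ there is a
natural morphism $\tau_\chi : A \to T_\chi A$.

For continuous functions $f \le g$ on $N$ put
$$ \la f \ra = \kk_{t \ge f(x)}, \qquad
\la f,g \ra = \kk_{f(x) \le t < g(x)} . $$
The second sheaf is the fiber of the restriction
$\la f \ra \to \la g \ra$. If $f',g'$ are uniformly within $c$ of
$f,g$, then the restriction maps give a factorization
\begin{equation} \label{close}
\tau_{2c} : \la f,g \ra \to T_c \la f',g' \ra \to T_{2c} \la f,g \ra .
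\end{equation}
For arbitrary continuous $f,g$, contracting the $t$-direction gives
\begin{equation} \label{hom}
\Hom^i(\la f \ra, \la g \ra) = H^i(N, \{ g < f \}) .
\end{equation}
On $\R^n \times N$ we write $\star$ for convolution in both
$x \in \R^n$ and $t$. We use the following facts.

\begin{enumerate}
\item[(S1)] An object vanishes over an open set $U$ if and only if its
reduced microsupport misses $T^*U$. The reduced microsupport of a cone
or direct sum lies in the closure of the union of those of its terms,
and $\RS(A \boxtimes A') \subset \RS(A) \times \RS(A')$. If $f$ is of
class $C^1$ then $\RS(\la f \ra)$ is the graph of $df$. See
\cite[Chapter V]{ks}, \cite{gs}, \cite[Section 3]{gv}.

\item[(S2)] Let $\Omega \subset T^*N$ be open. If $\Hom^*(W,A) = 0$
whenever $\RS(W)$ is a compact subset of $\Omega$, then
$\RS(A) \cap \Omega = \emptyset$ \cite[Lemma 3.2]{gv}.

\item[(S3)] Let $A \in \T(\R^n \times N)$ and let $\xi$ be the covector
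dual to $x \in \R^n$. If $|\xi| \le b < a$ on $\RS(A)$, then
$A \star \la a|x| \ra \to A$ is an isomorphism and $|\xi| \le a\zeta$
on $\MS(A)$. This is the microlocal cut-off lemma; see
\cite[Section 5.2]{ks}, \cite[Section 3]{gs}.

\item[(S4)] For a non-degenerate quadratic form $q$ on $\R^n$, the
functor $A \mapsto A \star \la q \ra$ is an autoequivalence of
$\T(\R^n)$. It moves reduced microsupports by
$(x,\xi) \mapsto (x + (dq)^{-1}\xi,\xi)$. Up to translations $T_q$ and
a linear change of coordinates, it is the Fourier transform of
\cite[Section 3]{tam}.

\item[(S5)] Let $H = (H_s)$ be a compactly supported Hamiltonian on
$T^*N$ with flow $\psi_s$. Each $A \in \T(N)$ extends uniquely to a
family over the $s$-line whose microsupport is the trace of $\MS(A)$
under the homogeneous lift of $\psi_s$, the reduced covector dual to
$s$ being $H_s$. Restriction to $s = 1$ gives an autoequivalence $K_H$
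commuting with $T_c$ and $\tau_c$, and
$\RS(K_H A) = \psi_1(\RS(A))$. The same holds for families over any
contractible manifold. See \cite[Theorem 3.7, Remark 3.9, Proposition
3.12]{gks} and \cite{gs}. We normalize signs so that a function $\chi$
on $N$ acts by $T_\chi$.

\item[(S6)] Let $(A_p)_{p \in \R^2}$ be a family in $\T(N)$ for which
both reduced covectors dual to $p$ are non-negative. There are
continuation morphisms $A_p \to A_{p'}$ for $p \le p'$, natural in the
family and compatible with composition. They depend only on the
restriction of the family to the segment $[p,p']$. They are
isomorphisms for a constant family, and are the morphisms $\tau$ for
the family $T_s A$. See \cite[Proposition 5.2.3]{ks},
\cite[Proposition 4.8]{gks}, \cite[Section 3]{kuo}.
\end{enumerate}

We also write $K_\psi$ for $K_H$. By the uniqueness in (S5), these
functors are compatible with composition and conjugation of isotopies
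and with $\boxtimes$. Moreover $K_H A \cong A$ if $H_s$ vanishes on
$\psi_s(\RS(A))$ for all $s$. In particular, when $\RS(A)$ is compact we
may define $K_H A$ for any $H$ with complete flow by cutting off.

\begin{definition}
A {\em Whitney lens} on $\R^n$ is a sheaf $\la m - w, m + w \ra$ of the
following form. The function $m$ is smooth. The function $w$ vanishes
outside a ball $|x - y| < r$. Inside the ball it is smooth and
positive, its only critical point is a non-degenerate maximum, and near
the boundary it is a constant multiple of $(r^2 - |x-y|^2)^{3/2}$. A
{\em Whitney sheaf} is the image of a Whitney lens under some $K_H$.
\end{definition}

A Whitney sheaf has compact support. Its microsupport is the cone over
an embedded Legendrian sphere, along which it is simple in the sense of
\cite[Section 7.5]{ks}. Its reduced microsupport is an immersed
Lagrangian sphere with one transverse double point. Every non-empty
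open subset of $T^*\R^n$ contains the reduced microsupport of a Whitney
lens.

\subsection{Torsion orders}

For $A,E \in \T(N)$, let $o(A,E)$ be the infimum of the numbers
$c \ge 0$ such that $\tau_c \circ f = 0$ for all $a \in \R$ and all
$f \in \Hom^*(A,T_a E)$. The {\em torsion order} of $A$ is
$o(A) = o(A,A)$. By naturality of $\tau$, it is the infimum of the
numbers $c$ such that $\tau_c = 0$ on $A$.

\begin{lemma} \label{order}
\begin{enumerate}
\item[(a)] We have $o(A,E) \le \min(o(A),o(E))$ and
$o(\bigoplus A_i,E) = \sup o(A_i,E)$. The number $o(A,E)$ is unchanged
if $A$ is shifted or translated by a constant, or if $K_H$ is applied
to both objects.
\item[(b)] For an exact triangle $A' \to A \to A''$ we have
$o(A,E) \le o(A',E) + o(A'',E)$.
\item[(c)] If $\tau_c$ on $A$ factors through some $T_b A'$, then
$o(A,E) \le o(A',E) + c$.
\item[(d)] Let $A' \to A \to A''$ be an exact triangle in which
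$A \to A''$ factors through $\tau_s : A \to T_s A$. If
$o(A) < \infty$ and $o(A',E) < s$, then $o(A,E) \le o(A',E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a)--(c) follow from the naturality of $\tau$ and the long exact
sequence for $\Hom$. For (d), choose $c$ with $o(A',E) < c < s$ and let
$f \in \Hom^*(A,T_a E)$. Then $\tau_c f$ vanishes on $A'$, so it
factors through $A''$ and hence through $\tau_s$. By naturality
$\tau_c f = \tau_s f_1$ for some $f_1 \in \Hom^*(A,T_{a+c-s}E)$.
Repeating the argument gives $\tau_c f = \tau_{c + j(s-c)} f_j$ for
every $j$. This vanishes for large $j$ because $o(A)$ is finite.
\end{proof}

\subsection{Cutting and transplanting}

\begin{lemma} \label{cut}
Let $H : T^*N \to [0,1]$ be smooth with compact support and let
$s > 0$. Then $\tau_s$ is the composition of natural morphisms
$$ A \xrightarrow{\ c_A \ } K_{sH} A \xrightarrow{\ d_A \ } T_s A $$
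such that $\RS(\cone c_A) \subset \supp H$ and
$\RS(\cone d_A) \subset \supp(1-H)$.
\end{lemma}

\begin{proof}
The family $T_v K_{(u-v)H} A$ has reduced covectors $H$ and $1-H$ dual
to $u$ and $v$. Apply (S6) to the points $(0,0) \le (s,0) \le (s,s)$.
Along the diagonal the family is $T_u A$, so $d_A c_A = \tau_s$.

Suppose that $\RS(W)$ is compact and disjoint from $\supp H$. The
family for $W$ is constant along the first segment, so $c_W$ is an
isomorphism. For $f \in \Hom^*(W,A)$ we have
\begin{equation} \label{natural}
c_A \circ f = K_{sH}(f) \circ c_W .
\end{equation}
Since $K_{sH}$ is an equivalence, composition with $c_A$ is bijective
on $\Hom^*(W,-)$. Thus $\Hom^*(W,\cone c_A) = 0$, and (S2) gives the
first inclusion. If instead $\RS(W)$ is compact and disjoint from
$\supp(1-H)$, then $d_W$ is an isomorphism. The identity
$d_A \circ K_{sH}(f) = T_s(f) \circ d_W$ then gives the second
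inclusion in the same way.
\end{proof}

\noindent The second assertion of the next lemma is a form of
Tamarkin's separation theorem \cite{tam}.

\begin{lemma} \label{sep}
Let $W \in \T(\R^n \times N)$ have compact reduced microsupport, where
$n \ge 1$. Then $o(W) < \infty$. If $\RS(A) \cap \RS(W) = \emptyset$,
then $\Hom^*(W,A) = 0$.
\end{lemma}

\begin{proof}
Choose $b$ with $|x|,|\xi| < b$ on $\RS(W)$, and $v \in \R^n$ with
$|v| > 2b$. Convolve $W$ with the restriction maps
$$ \la b|x| \ra \to \la b|x-v| + b|v| \ra \to \la b|x| + 2b|v| \ra . $$
By (S3), $\tau_{2b|v|}$ on $W$ factors through an object whose support
is disjoint from that of $W$. Hence it vanishes.

For the second claim, take $H$ in Lemma \ref{cut} equal to $1$ near
$\RS(W)$ and $0$ near $\RS(A)$, and take $s > o(W)$. Then $c_A$ and
$d_W$ are isomorphisms and $c_W = d_W^{-1}\tau_s = 0$. By
\eqref{natural} every $f \in \Hom^*(W,A)$ is zero.
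\end{proof}

For an open set $\Omega \subset T^*\R^n$, we say that two objects are
{\em isomorphic over $\Omega$} if they are isomorphic in the quotient
of $\T(\R^n)$ by the objects whose reduced microsupport misses
$\Omega$. Such objects have the same reduced microsupport in $\Omega$.
Objects with isomorphic restrictions to an open set $D \subset \R^n$
are isomorphic over $T^*D$.

\begin{corollary} \label{transplant}
Suppose that $A,A' \in \T(\R^n)$ are isomorphic over $\Omega$ and that
$w : W \to A$ is a morphism with $\RS(W)$ a compact subset of $\Omega$.
Then there is a morphism $w' : W \to A'$ whose cone is isomorphic over
$\Omega$ to that of $w$.
\end{corollary}

\begin{proof}
By Lemma \ref{sep}, $W$ is left orthogonal to the objects that are
killed in the quotient. So morphisms out of $W$ are the same before and
after passing to the quotient.
\end{proof}

\section{Sheaves over a closed symplectic manifold}

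In this section we attach to $X$ a category of sheaves on which
Hamiltonian isotopies act. We write $B(r)$ for the open ball of radius
$r$ about the origin in $T^*\R^n$.

\subsection{Presentations}

\begin{definition}
A {\em presentation} of $X$ consists of a manifold $N$, a coisotropic
submanifold $Z \subset T^*N$, an open ball $B'$ in a symplectic vector
space, a closed ball $B_0' \subset B'$, and a proper submersion
$Z \to X \times B'$. The product symplectic form is required to pull
back to the restriction of the form on $T^*N$. We denote by
$C \subset Z$ the preimage of $X \times B_0'$ and by $\pi : C \to X$
the projection.
\end{definition}

Composing the projection to $X$ with a symplectomorphism gives another
presentation.

Fix a presentation. If $R \in \T(N)$ has $\RS(R) \subset C$, its
{\em shadow} is $\sh(R) = \pi(\RS(R))$. It will be useful to have an
auxiliary linear factor. Put $\hat X = T^*\R^n \times X$, and let
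$\D \subset \T(\R^n \times N)$ consist of the objects $A$ for which
$\RS(A)$ is a compact subset of $T^*\R^n \times C$. The shadow of
$A \in \D$ is
$$ \sh(A) = (\id \times \pi)(\RS(A)) \subset \hat X . $$

\begin{lemma} \label{action}
A Hamiltonian $H$ on $\hat X$ with complete flow $\psi_s$ acts on $\D$
by an autoequivalence $K_H$, with $\sh(K_H A) = \psi_1(\sh(A))$. Up to
isomorphism of objects, the action is compatible with composition and
conjugation of isotopies, and $K_H A \cong K_{H'} A$ if $H_s = H'_s$
near $\psi_s(\sh(A))$ for all $s$. If $H$ is pulled back from one
factor of $\hat X$, then it acts on $F \boxtimes R$ through the
corresponding factor.
\end{lemma}

\begin{proof}
Pull $H$ back to $T^*\R^n \times Z$. Extend it using a tubular
neighborhood, and cut it off away from $T^*\R^n \times C$. The
resulting function $\tilde H$ is constant along the characteristic
leaves of $T^*\R^n \times Z$ near $T^*\R^n \times C$. Therefore its
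flow preserves $T^*\R^n \times C$ and covers $\psi_s$. Put
$K_H = K_{\tilde H}$.

Suppose that two Hamiltonians upstairs have flows preserving
$T^*\R^n \times C$, and that they restrict there to the pull-backs of
$H$ and $H'$ and cover the flows of $H$ and $H'$. Suppose also that
$H_s = H'_s$ near $\psi_s(\sh(A))$. The composition of one flow with
the inverse of the other preserves the preimage of $\sh(A)$, and its
Hamiltonian vanishes on that set. So it fixes $A$ up to isomorphism.
This proves independence of the extension and the statement about $H'$.
The remaining claims follow from the corresponding ones in (S5).
\end{proof}

\begin{lemma} \label{cutX}
Let $H : X \to [0,1]$ be smooth with flow $\psi_s$, and let $s,r > 0$.
Suppose that $A \in \D$ has shadow in $\ol B(r) \times S$ with $S$
closed, and put $S' = S \cup \psi_s(S)$. Then the fiber of
$\tau_s : A \to T_s A$ is an extension of two objects of $\D$ with
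shadows in
$$ \ol B(r) \times (S' \cap \supp H) \quad \text{and} \quad
\ol B(r) \times (S' \cap \supp(1-H)) . $$
\end{lemma}

\begin{proof}
We may choose $\tilde H$ compactly supported with values in $[0,1]$,
and constant near each point of $\ol B(r) \times C$ lying over the
interior of $\{ H = 0 \}$ or of $\{ H = 1 \}$. Now apply Lemma
\ref{cut} and the octahedral axiom.
\end{proof}

\subsection{Existence of presentations}

\begin{proposition} \label{exist}
There is a presentation of $X$ with the following property. For every
non-empty open set $U \subset X$ and every $r > 0$, some $E \in \D$ has
$\sh(E) \subset B(r) \times U$ and $o(E) > 0$.
\end{proposition}

\begin{proof}
Write $[\omega]$ as a real linear combination of $l$ integral classes,
and let $P_1 \to X$ be the $T^l$-bundle with these Chern classes. A
linear combination of connection forms, corrected by a form pulled back
from $X$, gives an invariant one-form $\alpha$ on $P_1$ whose
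differential is the pull-back of $\omega$. The moment map of $T^*P_1$
takes a constant value $a$ on the graph of $\alpha$. After changing the
sign of $\alpha$ if necessary, the graph descends to a symplectic
embedding of $X$ in the symplectic quotient $X_1$ of $T^*P_1$ at level
$a$.

Choose a Hermitian bundle $\nu \to X$, of rank $k$ say, whose sum with
the symplectic normal bundle of $X$ in $X_1$ is trivial. Let $P$ be the
fiber product of $P_1$ with the unitary frame bundle of $\nu$. The
group $G = T^l \times U(k)$ acts freely on
$$ T^*P \times \C^k = T^*N, \qquad N = P \times \R^k , $$
where $U(k)$ acts on $\C^k$ by the standard representation and $T^l$
acts trivially on $\C^k$. Let $\mu$ be the moment map, and regard $a$
as a central value. The quotient $X_2 = \mu^{-1}(a)/G$ contains $X_1$
as the locus where the $\C^k$-coordinate vanishes, with normal bundle
the pull-back of $\nu$. Hence $X \subset X_2$ has trivial symplectic
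normal bundle, and so it has a neighborhood $X \times B'$. Let $Z$ be
the preimage of this neighborhood in $\mu^{-1}(a)$, and let $B_0'$ be a
smaller concentric closed ball. This defines the presentation.

To construct $E$, choose a coordinate ball $V \subset U$ and a
trivialization $P|_V = G \times V$. The slice at the identity of $G$
identifies the part of $X_2$ over $V$ with $T^*(V \times \R^k)$. Choose
a Whitney lens $A$ on $V \times \R^k$ whose reduced microsupport lies in
$U \times B_0'$ under this identification. We spread $A$ out over $G$.

The group $G$ acts on $T^*(V \times \R^k)$ through $\C^k$, and we use
the equivariant moment map $\mu_{\C^k} - a$. Let $\tilde G$ be the
universal cover of $G$. By (S5), a path in $\tilde G$ from the identity
to $g$ transports $A$ to an object $A_g$. By (S5) with two parameters,
the isomorphism class of $A_g$ depends only on $g$. Over each
contractible open subset of $\tilde G$ the objects $A_g$ form a family
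as in (S5), and two such families are isomorphic over any contractible
overlap. The endomorphisms of such a family are those of $A$. They
vanish in negative degree and form the field $\mathbb{F}_2$ in degree
zero. Hence the isomorphisms on overlaps are unique, and the families
on a good cover of $\tilde G$ glue \cite[3.2.4]{bbd}.

Push the glued object forward with proper supports along the covering
$\tilde G \to G$, and extend by zero to obtain $R \in \T(N)$. Locally
on $G$ it is a direct sum of the families above. The formula for the
parameter covector in (S5) says that their reduced microsupports lie in
$\mu^{-1}(a)$, and by construction they lie over $\RS(A) \subset X_2$.
Thus $\RS(R) \subset C$ and $\sh(R) \subset U$.

Let $E = F \boxtimes R$ for a Whitney lens $F$ with
$\RS(F) \subset B(r)$. The restriction of $R$ to the identity of $G$
has $A$ as a summand. So the restriction of $E$ to some point of
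$\R^n \times N$ has a summand $\kk_{[b,b')} * \kk_{[c,c')}$ with
$b < b'$ and $c < c'$. Its torsion order is $\min(b'-b,c'-c) > 0$.
\end{proof}

\subsection{Charts}

\begin{lemma} \label{charts}
There are $\rho > 0$ and finitely many symplectic embeddings
$\iota_\alpha : B(300\rho) \to X$ with the following properties. The
sets $U_\alpha = \iota_\alpha(B(\rho))$ cover $X$. If
$\iota_\alpha(B(7\rho))$ meets $\iota_\beta(B(7\rho))$, then
$\iota_\beta = \iota_\alpha \circ \chi_1$ on $B(7\rho)$ for some
Hamiltonian isotopy $\chi$ supported in $B(100\rho)$.
\end{lemma}

\begin{proof}
Fix a compatible metric. For small $\rho$, each point of $X$ is the
center of a $2$-bi-Lipschitz Darboux chart defined on $B(300\rho)$.
Choose finitely many for which the $U_\alpha$ cover. For charts meeting
as stated, $\kappa = \iota_\alpha^{-1}\iota_\beta$ is defined and
$4$-Lipschitz on $B(8\rho)$, and $|\kappa(0)| \le 56\rho$. Deform
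$\kappa$ to its affine approximation through the maps
$\kappa(0) + (\kappa(uz) - \kappa(0))/u$. Then deform the linear part
to the identity using the polar decomposition, and the constant term to
zero. The images of $B(8\rho)$ stay in $B(88\rho)$. Cutting off the
Hamiltonian of this isotopy gives $\chi$.
\end{proof}

We fix $\rho$ and the charts from now on. They do not depend on a
presentation. Let $\Theta_\alpha$ be a Hamiltonian isotopy of $\hat X$
whose Hamiltonian has compact support and, in the coordinates
$(w,\iota_\alpha(z))$ on the ball $|w|^2 + |z|^2 \le (200\rho)^2$,
generates the rotation
$$ (w,z) \mapsto (w\cos\theta - z\sin\theta,\ w\sin\theta +
z\cos\theta), \qquad 0 \le \theta \le \pi/2 . $$
Let $\T_\alpha \subset \T(N)$ consist of the objects $R$ with
$\RS(R) \subset \pi^{-1}(\ol U_\alpha)$. For $R \in \T_\alpha$, and
$F \in \T(\R^n)$ with compact reduced microsupport in $B(100\rho)$,
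define
$$ F \boxtimes_\alpha R = K_{\Theta_\alpha}(F \boxtimes R) \in \D . $$
This operation is exact in $F$ and commutes with direct sums. It places
$F$ in the chart $\iota_\alpha$, in the sense that
\begin{equation} \label{placed}
\sh(F \boxtimes_\alpha R) \subset \ol B(\rho) \times
\iota_\alpha(\RS(F)), \qquad o(F \boxtimes_\alpha R) \le o(F) .
\end{equation}

\begin{lemma} \label{change}
Let $\alpha,\beta,\chi$ be as in Lemma \ref{charts}. There is an
equivalence $g : \T_\beta \to \T_\alpha$ such that
$F \boxtimes_\beta R \cong (K_\chi F) \boxtimes_\alpha g(R)$ whenever
$\RS(F) \subset B(6\rho)$ and $R \in \T_\beta$.
\end{lemma}

\begin{proof}
Let $\hat\chi$ be the isotopy of $X$ obtained from $\chi$ using
$\iota_\alpha$. It takes $\ol U_\alpha$ to $\ol U_\beta$, and we put
$g = K_{\hat\chi}^{-1}$. The Hamiltonians of
$\hat\chi_1 \Theta_\alpha \hat\chi_1^{-1}$ and $\Theta_\beta$ agree on
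the ball of radius $7\rho$ in the coordinates for $\iota_\beta$. That
ball contains the trajectory of $\sh(F \boxtimes R)$. By Lemma
\ref{action},
$$ F \boxtimes_\beta R \cong K_{\hat\chi} K_{\Theta_\alpha}
K_{\hat\chi}^{-1}(F \boxtimes R) \cong K_{\hat\chi} K_{\Theta_\alpha}
(F \boxtimes g(R)) . $$
On $B(100\rho) \times \ol U_\alpha$, the conjugate of $\hat\chi$ by the
end point of $\Theta_\alpha$ has the same Hamiltonian as $\chi$ acting
on the first factor. So the right side is
$K_{\Theta_\alpha}(K_\chi F \boxtimes g(R))$.
\end{proof}

\section{Resolution of a double point} \label{localsec}

In this section we work in $T^*\R^n$ with $n \ge 2$. Let $\Lambda_0$ be
the zero section and $\Lambda_1$ the graph of $d|x|^2$. For
$A \in \T(\R^n)$ and $j \in \Z$ put
$$ A^{(j)} = T_{-j} A\,[j(n-1)] . $$

\begin{theorem} \label{local}
There are a number $c$, a connected properly embedded Lagrangian
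$\Lambda \subset T^*\R^n$ equal to $\Lambda_0 \cup \Lambda_1$ outside a
compact set, and a morphism
$$ w : W \to F := \bigoplus_{j \in \Z} \big( \la 0 \ra \oplus
\la |x|^2 - c \ra \big)^{(j)} $$
such that $\RS(W)$ is compact and $\RS(\cone w) \subset \Lambda$. If
$n$ is odd, the orientations of the two ends as graphs extend over
$\Lambda$.
\end{theorem}

\subsection{A single surgery}

Let $q$ be a non-degenerate quadratic form of index $i$ on $\R^n$. By
\eqref{hom}, $\Hom^*(\la 0 \ra,\la q \ra)$ has dimension one and lies in
degree $i$. The same holds over any ball about the origin. Let $C_q$ be
the fiber of the non-zero morphism $\la 0 \ra \to \la q \ra[i]$.

\begin{lemma} \label{neck}
Let $\Omega$ be a neighborhood of $0 \in T^*\R^n$. There is an embedded
Lagrangian cylinder $\Lambda_q \cong S^{n-1} \times \R$ which agrees,
outside a compact subset of $\Omega$, with the union of $\Lambda_0$ and
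the graph of $dq$. There is a morphism $W_q \to C_q$ with $\RS(W_q)$
compact in $\Omega$, whose cone has reduced microsupport in
$\Lambda_q$. The orientations of the two ends as graphs extend over
$\Lambda_q$ if and only if $i$ is odd.
\end{lemma}

\begin{proof}
The dilation $(x,t) \mapsto (\lambda x,\lambda^2 t)$ preserves $C_q$
and scales reduced microsupports by $\lambda$. So we may take
$\Omega = T^*\R^n$.

First let $q = |x|^2$, so that $C_q = \la 0,|x|^2 \ra$. Let $w$ be a
radial function which vanishes for $|x| \le 1$ and equals
$(|x|^2 - 1)^{3/2}$ for $|x|$ slightly larger than $1$. We require it
to be smooth with positive radial derivative for $|x| > 1$, and to
equal $|x|^2/2$ for large $|x|$. Choose a smooth function $m$, equal to
$|x|^2/2$ for large $|x|$, with $m - w \ge 0$ and $m + w \ge |x|^2$.
The graphs of $d(m \pm w)$ over $|x| \ge 1$ form a smooth embedded
cylinder $\Lambda_q$, which folds over the unit sphere. It contains the
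reduced microsupport of $\la m - w,m + w \ra$. The restriction map
$C_q \to \la m - w,m + w \ra$ is an isomorphism over the complement of
a compact set. Hence its fiber $W_q$ has compact reduced microsupport.
Because of the fold, an orientation of $\Lambda_q$ agrees with the
graph orientation on exactly one end.

For general $q$, make a linear change of coordinates so that
$q = \sum_j \pm 2x_j^2$. Let $q_0 = \sum_j b_j x_j^2$, where $b_j = -2$
if the $j$-th sign is positive and $b_j = -2/3$ otherwise. Completing
the square gives
$$ \la 0 \ra \star \la q_0 \ra = \la 0 \ra[-n], \qquad
\la |x|^2 \ra \star \la q_0 \ra = \la q \ra[i-n] . $$
So the equivalence in (S4) takes $C_{|x|^2}$ to $C_q[-n]$, and it moves
reduced microsupports by a linear symplectic map. Apply it to the
morphism already constructed. The linear map preserves intersection
signs. The intersection sign of the graphs of $0$ and $dq$ is $(-1)^i$
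times that for $q = |x|^2$, which gives the statement on orientations.
\end{proof}

\subsection{Seven double points}

Write $x = (x_1,x') \in \R \times \R^{n-1}$. Choose a smooth function
$u(x_1)$ with minima of value $-1$ at $\pm 1,\pm 3$, maxima of value
$0$ at $0,\pm 2$, and no other critical points. We take $u$ quadratic
and non-degenerate near each critical point, and equal to $x_1^2 - c$
for large $|x_1|$, for some constant $c$. Put
$$ h(x) = |x|^2 - c + \beta(|x'|)\,\big(u(x_1) - x_1^2 + c\big) . $$
Here $\beta$ is a compactly supported function with values in $[0,1]$
and $|\beta'| \le 1$, equal to $1$ on an interval $[0,r]$. If $r$ is
large then $h$ is positive and has no critical points for
$|x'| \ge r$. Thus $h$ has four minima $y_1,\ldots,y_4$ of value $-1$,
three saddles $z_1,z_2,z_3$ of index one and value $0$, and no other
critical points. The set $\{ h < 0 \}$ has four components
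$O_i \ni y_i$, and $z_i \in \ol O_i \cap \ol O_{i+1}$. The graph of $dh$
meets $\Lambda_0$ in seven points and equals $\Lambda_1$ outside a
compact set.

Let $V = \kk^2$. It contains exactly three lines, which we label
$$ \ell_0, \qquad \ell_1 = \ell_3, \qquad \ell_2 = \ell_4 . $$
Let $Y$ be the quotient of the constant sheaf $V$ on $\R^n \times \R$
by the subsheaf generated by $V$ on $\{ t < \min(0,h) \}$, by $\ell_0$
on $\{ t < h \}$, and by $\ell_i$ on $O_i \times \{ t < 0 \}$ for
$i = 1,\ldots,4$. The image of $\ell_0$ gives an exact sequence
\begin{equation} \label{ext}
0 \to \la h \ra \to Y \to \la 0 \ra \to 0 ,
\end{equation}
and over $O_i$ we have
\begin{equation} \label{split}
Y = (\ell_0 \otimes \la h \ra) \oplus (\ell_i \otimes \la 0 \ra) .
\end{equation}
The sequence \eqref{ext} does not split over any ball about $z_i$.
Indeed a splitting would be a non-zero vector whose image in $Y$
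vanishes for $t < 0$, and such a vector would lie in
$\ell_i \cap \ell_{i+1} = 0$. Hence near each saddle $Y$ is isomorphic
to $C_q$, where $q$ is the quadratic form that gives $h$ there.

We now link the objects $Y^{(j)}$ at the minima. Let
$$ J = \bigoplus_{i=1}^4 \kk_{\{ y_i \} \times [-1,\infty)} . $$
Projection to the first summand of \eqref{split}, followed by
restriction to $y_i$, gives a surjection $\lambda : Y \to J$. Let $Y'$
be its kernel and $\partial : J[-1] \to Y'$ the connecting morphism.
Over $O_i$ the sheaf $Y'$ still has the summand
$\ell_i \otimes \la 0 \ra$. The Gysin morphisms
$\kk_{\{ y_i \} \times [-1,\infty)} \to \la -1 \ra[n]$, followed by the
inclusions of these summands, define
$$ \gamma : J[-1] \to T_{-1} Y'[n-1] = (Y')^{(1)} . $$
A morphism out of $J$ depends only on the target near the points $y_i$,
so $\gamma$ is globally defined. For $j \in \Z$ put
$$ \G_j = \cone \Big( \partial + \gamma : \bigoplus_{l \ge j}
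J^{(l)}[-1] \to \bigoplus_{l \ge j} (Y')^{(l)} \Big) , $$
and let $\G$ be the same cone with both sums taken over all
$l \in \Z$. There are morphisms $\G_j \to \G$ and exact triangles
\begin{equation} \label{filt}
\G_{j+1} \to \G_j \to Y^{(j)} \to \G_{j+1}[1] .
\end{equation}
The composition of the last arrow with
$\G_{j+1}[1] \to Y^{(j+1)}[1]$ is $e^{(j)}$, where
$$ e : Y \to T_{-1} Y[n] $$
is $\gamma \circ \lambda$ followed by the inclusion of $Y'$ in $Y$.

The local structure of $\G$ is as follows. Away from the points $y_i$
it is $\bigoplus_j Y^{(j)}$. Over $O_i$, \eqref{split} shows that it is
the direct sum over $j$ of the objects $M^{(j)}$, where $M$ is the fiber
of the morphism $\la h \ra \to \la -1 \ra[n]$ given by restriction to
$y_i$ and the Gysin morphism. Under \eqref{hom} this morphism is the
generator of $H^n(O_i,O_i \setminus \{ y_i \})$. So near $y_i$ the
object $T_{-h} M$ is $C_q$ for a negative definite form $q$. In
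particular $\RS(\G)$ lies in the union of $\Lambda_0$ and the graph of
$dh$.

\subsection{Triviality outside a compact set}

The next lemma is the reason for using four minima.

\begin{lemma} \label{trivial}
There are a compactly supported smooth function $\chi \ge 0$ on $\R^n$
and a morphism $F \to T_{2\chi}\G$ which is an isomorphism over the
complement of $\supp \chi$.
\end{lemma}

\begin{proof}
Let $D \subset \R^n$ be a closed ball whose interior contains the sets
$O_i$ and the set where $h \neq |x|^2 - c$. Choose $\chi$ so that
$$ \chi \ge 3 + |c| + \max_D \big( |h| + |x|^2 \big) $$
on a neighborhood of $D$.

{\em Step 1: we have $\tau_\chi \circ e = 0$.} The morphism $e$ factors
through the restriction $Y \to Y_D := Y \otimes \kk_{D \times \R}$. The
kernel of the surjection $V_{D \times \R} \to Y_D$ is supported in
$D \times \{ t \le \max_D |h| \}$. This set is disjoint from the
support of $T_{\chi - 1} Y$. Let $p : \R^n \times \R \to \R^n$ be the
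projection. Since $p_* \la f \ra$ is the constant sheaf for every $f$,
\eqref{ext} shows that the quotient map identifies $p_* T_{\chi-1} Y$
with the constant sheaf $V$. Therefore
\begin{align*}
\Hom^n(Y_D,T_{\chi-1} Y) &= \Hom^n(V_{D \times \R},T_{\chi-1} Y)
= \Hom^n(V_D,V) \\ &= \End(V) \otimes H^n_D(\R^n) = \End(V) .
\end{align*}
The Gysin class of any point of $D$ generates $H^n_D(\R^n)$. So by
\eqref{split} the contribution of $y_i$ to $\tau_\chi \circ e$ is the
endomorphism
$$ V \to V/\ell_i \cong \ell_i \subset V . $$
Over $\mathbb{F}_2$ this endomorphism depends only on the line
$\ell_i$. Since $\ell_1 = \ell_3$ and $\ell_2 = \ell_4$, the four
contributions add up to zero.

{\em Step 2: the morphism $\tau_\chi : Y^{(j)} \to T_\chi Y^{(j)}$ lifts
to $T_\chi \G_j$.} For every open set $O \subset \R^n$ we have
$H^i(\R^n,O) = 0$ for $i > n$. If $l \ge j + 2$, then
$1 + (l-j)(n-1) \ge 2n - 1 > n$. So \eqref{hom} and \eqref{ext} give
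$$ \Hom^1(Y^{(j)},T_\chi Y^{(l)}) = 0, \qquad l \ge j + 2 . $$
The complex $\G_l$ lies in degrees at most $-l(n-1)$. The functor
$\Hom^*(\la f \ra,-)$ is computed from sections over $\R^{n+1}$ and
over $\{ t < f \}$, which have finite cohomological dimension. Hence
$\Hom^1(Y^{(j)},T_\chi \G_l) = 0$ for large $l$. Descending induction
using \eqref{filt} gives the same vanishing for $l = j + 2$. It follows
that
$$ \Hom^1(Y^{(j)},T_\chi \G_{j+1}) \to
\Hom^1(Y^{(j)},T_\chi Y^{(j+1)}) $$
is injective. The obstruction to the lift lies in the first group, and
its image in the second is $\tau_\chi \circ e^{(j)}$. By Step 1 it
vanishes.

The sum of the lifts is a morphism
$\bigoplus_j Y^{(j)} \to T_\chi \G$. Over the complement of
$\supp \chi$ both sides are $\bigoplus_j Y^{(j)}$. The summands lie in
distinct cohomological degrees, and the morphism induces the identity
on each cohomology sheaf. So it is an isomorphism there.

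{\em Step 3: splitting $Y$.} The sheaf $T_\chi Y$ is supported in
$\{ t \ge 0 \}$. Hence a vector of $V$ outside $\ell_0$ defines a
morphism $\la 0 \ra \to T_\chi Y$. Since $h + \chi \ge |x|^2 - c$, there
is also a morphism
$\la |x|^2 - c \ra \to \la h + \chi \ra \subset T_\chi Y$. By
\eqref{ext} their sum is an isomorphism over the complement of
$\supp \chi$. We obtain a morphism $F \to T_\chi \bigoplus_j Y^{(j)}$.
Its composition with $T_\chi$ of the morphism in Step 2 is the one
required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Choose disjoint small neighborhoods of the seven double points. Over
each of them $\G$ is a direct sum of shifts and translates of one
object $C_q$, after applying $T_{-h}$ in the case of a minimum. Apply
Lemma \ref{neck} to each summand and use Corollary \ref{transplant}.
We obtain a morphism $\G \to \G'$ whose fiber has compact reduced
microsupport, such that $\RS(\G')$ lies in the Lagrangian $\Lambda'$
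obtained by inserting seven cylinders. This Lagrangian is connected and
embedded. The indices of the forms $q$ are $1$ and $n$, so for odd $n$
the graph orientations extend over $\Lambda'$.

Let $\Lambda$ be the fiberwise translate of $\Lambda'$ by $2d\chi$, and
let $W$ be the fiber of the composition
$$ F \to T_{2\chi}\G \to T_{2\chi}\G' . $$
The fiber of the first arrow is supported over $\supp \chi$, and its
reduced microsupport lies in a finite union of graphs. So the fibers of
both arrows have compact reduced microsupport, and hence so does $W$.
The cone of $W \to F$ is $T_{2\chi}\G'$.
\end{proof}

\begin{remark}
The simplest candidate for $h$ has two minima and one saddle. For that
choice the endomorphism in Step 1 is the sum of two different nilpotent
elements of $\End(V)$, and it does not vanish.
\end{remark}

\subsection{Double points of Whitney sheaves}

For $A \in \T(\R^n)$ let $A^\infty$ be the direct sum of countably many
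copies of each of the objects $T_a A[d]$, for $a \in \R$ and
$d \in \Z$. It has the same reduced microsupport and torsion order as
$A$.

\begin{corollary} \label{resolve}
Let $A$ be a finite direct sum of Whitney sheaves, and let $p$ be a
point at which exactly two sheets of the corresponding spheres meet,
transversally. Let $\delta > 0$. There is an arbitrarily small
neighborhood $\Omega$ of $p$ with the following property. There are a
connected properly embedded Lagrangian $\Lambda_p \subset \Omega$, equal
to $\RS(A)$ outside a compact subset of $\Omega$, and a morphism
$w_p : W_p \to A^\infty$, such that $\RS(W_p)$ is a compact subset of
$\Omega$ and
$$ o(W_p) \le \delta, \qquad
\RS(\cone w_p) \cap \Omega \subset \Lambda_p . $$
If $n$ is odd, any given orientations of the two sheets can be made to
extend over $\Lambda_p$.
\end{corollary}

\begin{proof}
The statement is invariant under Hamiltonian isotopy. So we may assume
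that $p = 0$ and that near $p$ the sheets are $\Lambda_0$ and
$\Lambda_1$. For odd $n$, exchanging the sheets reverses their
intersection sign. In that case we order them so that the given
orientations are both the graph orientations or both their opposites.
After a generic Hamiltonian perturbation supported away from $p$, the
fiber $T_0^*\R^n$ is transverse to all the spheres, and the points of
each Legendrian sphere over $x = 0$ have distinct $t$-coordinates.

Over a small ball $D$ about $0$, the front of each summand of $A$ is
then a union of disjoint graphs $f_1 < \cdots < f_r$. After
straightening these graphs, the summand is pulled back from a
constructible sheaf on $\R$ with compact support. So over $D$ it is a
direct sum of shifts of sheaves $\la f_i,f_j \ra$. By simplicity each
graph occurs exactly once.

Shrink $D$ so that for $i < j$ there is a non-constant affine function
$b$ with $f_i < b < f_j$ on $D$. Let $\Omega \subset T^*D$ be a small
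ball about $p$ which misses the graphs of these finitely many $db$ and
all sheets other than the two through $p$. The restriction
$\la f_i \ra \to \la f_j \ra$ factors through $\la b \ra$, which is
zero over $\Omega$. Hence $\la f_i,f_j \ra$ is isomorphic over $\Omega$
to $\la f_i \ra \oplus \la f_j \ra[-1]$. It follows that $A^\infty$ is
isomorphic over $\Omega$ to $(\la 0 \ra \oplus \la |x|^2 \ra)^\infty$.

Apply the dilation $(x,t) \mapsto (\lambda x,\lambda^2 t)$ to Theorem
\ref{local}, giving $W_\lambda \to F_\lambda$. Then
$F_\lambda^\infty \cong (\la 0 \ra \oplus \la |x|^2 \ra)^\infty$ and
$o(W_\lambda) = \lambda^2 o(W)$, which is finite by Lemma \ref{sep}.
For small $\lambda$ the compact sets in Theorem \ref{local} are carried
into $\Omega$, and $o(W_\lambda) \le \delta$. Put
$W_p = W_\lambda^\infty$ and
$\Lambda_p = \lambda\Lambda \cap \Omega$, and apply Corollary
\ref{transplant}.
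\end{proof}

\section{Lagrangian barriers}

In this section we construct the Lagrangians of Theorems \ref{main} and
\ref{fine}. We continue to assume $n \ge 2$.

\begin{definition}
A closed subset $S \subset X$ is an {\em $\eps$-barrier} if, for every
presentation of $X$, every $E \in \D$ with shadow in
$\ol B(\rho) \times (X \setminus S)$ satisfies $o(E) \le \eps$.
\end{definition}

Symplectomorphisms permute the presentations. So the image of an
$\eps$-barrier under any symplectomorphism is again an $\eps$-barrier.

\begin{theorem} \label{barrier}
For every $\eps > 0$ there is a closed connected embedded Lagrangian
$L \subset X$ which is an $\eps$-barrier. For odd $n$ it can be chosen
orientable.
\end{theorem}

\subsection{Desingularization}

\begin{proposition} \label{desing}
Let $F_1,\ldots,F_m$ be Whitney sheaves with reduced microsupports in
$B(6\rho)$, and let $\alpha_1,\ldots,\alpha_m$ be indices of charts.
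Suppose that the union $\Sigma$ of the immersed spheres
$S_i = \iota_{\alpha_i}(\RS(F_i))$ is connected, and that its only
singularities are transverse double points. For every $\delta > 0$
there is a closed connected embedded Lagrangian $L \subset X$,
orientable if $n$ is odd, such that
$$ o(F_i \boxtimes_{\alpha_i} R, E) \le \delta $$
for every presentation, every $i$, every $R \in \T_{\alpha_i}$, and
every $E \in \D$ whose shadow misses $T^*\R^n \times L$.
\end{proposition}

\begin{proof}
Let $p$ be a double point of $\Sigma$, with sheets in $S_i$ and $S_j$,
$i \le j$. Put $i(p) = i$. If $i = j$, let $A_p = F_i$. If $i < j$,
choose an isotopy $\chi$ relating the charts $\alpha_i$ and $\alpha_j$
as in Lemma \ref{charts}, and let $A_p = F_i \oplus K_\chi F_j$. In
either case $\iota_{\alpha_i}(\RS(A_p)) = S_i \cup S_j$.

Apply Corollary \ref{resolve} to $A_p$ at the point corresponding to
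$p$. We obtain $\Omega_p$, $\Lambda_p$ and
$w_p : W_p \to A_p^\infty$. Choose the sets $\Omega_p$ so small that
their images in $X$ are disjoint and meet only the two sheets through
$p$. Let $L$ be obtained from $\Sigma$ by inserting the images of the
$\Lambda_p$. It is closed, connected and embedded, and for odd $n$ it
can be made orientable. None of these choices involves a presentation.

Now fix a presentation, an index $i_0$ and an object
$R \in \T_{\alpha_{i_0}}$. Consider the graph with vertices
$1,\ldots,m$ and with one edge for each $p \in S_i \cap S_j$, $i < j$.
Lemma \ref{change} attaches to this edge an equivalence
$g_p : \T_{\alpha_j} \to \T_{\alpha_i}$. An edge path from $i_0$ to $i$
transports $R$ to an object of $\T_{\alpha_i}$ by composing the
equivalences $g_p^{\pm 1}$. Let $R_i$ be the direct sum of these
objects over all reduced edge paths from $i_0$ to $i$. Then $R$ is a
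summand of $R_{i_0}$. Appending an edge and reducing is a bijection on
reduced paths, so $g_p(R_j) \cong R_i$ for every edge. Put
$$ Q_i = F_i^\infty \boxtimes_{\alpha_i} R_i, \qquad
Q = \bigoplus_{i=1}^m Q_i . $$
For $p \in S_i \cap S_j$ with $i < j$, Lemma \ref{change} gives
$$ Q_i \oplus Q_j \cong A_p^\infty \boxtimes_{\alpha_i} R_i . $$
For a double point of $S_i$ itself we have
$Q_i = A_p^\infty \boxtimes_{\alpha_i} R_i$. So the morphisms $w_p$
define a morphism
$$ W_\Sigma := \bigoplus_p W_p \boxtimes_{\alpha_{i(p)}} R_{i(p)}
\to Q . $$
By \eqref{placed} we have $o(W_\Sigma) \le \delta$. Let $Q'$ be the cone
of this morphism.

We claim that $\sh(Q') \subset \ol B(\rho) \times L$. By
\eqref{placed}, the shadow lies in $\ol B(\rho) \times X$, and away
from the images of the $\Omega_p$ it lies over $\Sigma$, which equals
$L$ there. Over the image of $\Omega_p$, the summands of $W_\Sigma$
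belonging to other double points have no reduced microsupport, and
neither do the summands of $Q$ belonging to other spheres. So there
$Q'$ has the same reduced microsupport as
$\cone(w_p) \boxtimes_{\alpha_{i(p)}} R_{i(p)}$. By \eqref{placed} and
Corollary \ref{resolve}, this lies over the image of $\Lambda_p$.

If the shadow of $E$ misses $T^*\R^n \times L$, then $o(Q',E) = 0$ by
Lemma \ref{sep}. Lemma \ref{order} gives
$o(Q,E) \le o(W_\Sigma) \le \delta$. Finally
$F_{i_0} \boxtimes_{\alpha_{i_0}} R$ is a summand of $Q$.
\end{proof}

\subsection{Detecting the torsion order} \label{gensec}

For $y \in \R^n$ with $|y| \le \rho$ put
$$ f_y = 2\rho|x - y|, \qquad g_y = \max(f_y,2\rho^2), \qquad
\Gamma_y = \la f_y,g_y \ra . $$

\begin{proposition} \label{detect}
There are constants $\eta_0,c_0 > 0$, depending only on the charts, with
the following property. Let $0 < \eta < \eta_0$, fix any presentation,
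and let $E \in \D$ have shadow in $\ol B(\rho) \times X$. Suppose that
\begin{equation} \label{test}
o(\Gamma_y \boxtimes_\alpha R,E) \le \eta \quad
\text{for all $\alpha$, all $|y| \le \rho$ and all $R \in \T_\alpha$.}
\end{equation}
Then $o(E) \le c_0 \eta$.
\end{proposition}

\begin{proof}
{\em Step 1: one chart.} Suppose that $(n+1)\eta < \rho^2$. We show
that
\begin{equation} \label{onechart}
o(A,E) \le (n+1)\eta \quad \text{if} \quad
\sh(A) \subset \ol B(\rho) \times U_\alpha .
\end{equation}
Apply $K_{\Theta_\alpha}^{-1}$ to $A$ and $E$, keeping the same names.
Then $\RS(A)$ is a compact subset of
$B(\rho) \times \pi^{-1}(\ol U_\alpha)$, and \eqref{test} becomes
$o(\Gamma_y \boxtimes R,E) \le \eta$.

Divide $\R^n$ into cubes of diameter $d$. Filtering by skeleta writes
$A$ as an iterated extension of $n + 1$ objects, each a direct sum of
terms $A \otimes \kk_\sigma$ over the open cells $\sigma$ of one
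dimension. A non-zero term has a point $y_\sigma \in \sigma$ with
$|y_\sigma| < \rho$. Let $R_\sigma \in \T(N)$ be the direct image of
$A \otimes \kk_\sigma$ along $\R^n$. By (S3), the microsupport of $A$
has $\xi = 0$ wherever $\zeta = 0$, so the tensor product is
non-characteristic. The estimates for such products and for proper
direct images \cite[Section 5.4]{ks} show that
$R_\sigma \in \T_\alpha$.

The object $(A \otimes \kk_\sigma) \star \Gamma_0$ is the direct image
along $y \in \sigma$ of the family $\Gamma_y \boxtimes A|_y$. For
$y \in \sigma$ the functions $f_y,g_y$ are within $2\rho d$ of
$f_{y_\sigma},g_{y_\sigma}$. By \eqref{close} on
$\sigma \times \R^n$, the morphism $\tau_{4\rho d}$ on
$(A \otimes \kk_\sigma) \star \Gamma_0$ factors through a translate of
$\Gamma_{y_\sigma} \boxtimes R_\sigma$. Lemma \ref{order} now gives
$o(A \star \Gamma_0,E) \le (n+1)(\eta + 4\rho d)$. Letting $d \to 0$,
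$$ o(A \star \Gamma_0,E) \le (n+1)\eta . $$

By (S3) we have
$A \cong A \star \la \rho|x| \ra \cong A \star \la f_0 \ra$. So
$A \star \Gamma_0$ is the fiber of the morphism
$A \star \la \rho|x| \ra \to A \star \la g_0 \ra$. This morphism factors
through $\tau_{\rho^2}$, because $\rho|x| + \rho^2 \le g_0$. Lemma
\ref{order}(d) and Lemma \ref{sep} give \eqref{onechart}.

{\em Step 2: patching.} Number the sets $U_\alpha$ as
$U_1,\ldots,U_M$. We prove the following statement by induction on $b$.
For each compact $S \subset U_1 \cup \cdots \cup U_b$ there is
$\eta_S > 0$, independent of the presentation and of $E$, such that
$$ o(A,E) \le b(n+1)\eta $$
whenever $\eta < \eta_S$ and $\sh(A) \subset \ol B(\rho) \times S$.

The case $b = 1$ is \eqref{onechart}. For $b > 1$ choose a smooth
function $H : X \to [0,1]$ with
$$ S \cap \supp H \subset U_b, \qquad
S \cap \supp(1-H) \subset U_1 \cup \cdots \cup U_{b-1} . $$
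Fix $s > 0$ so small that the same inclusions hold for
$S' = S \cup \psi_s(S)$, where $\psi_s$ is the flow of $H$. By Lemma
\ref{cutX}, \eqref{onechart} and the inductive hypothesis, the fiber
$A'$ of $\tau_s : A \to T_s A$ has $o(A',E) \le b(n+1)\eta$ for small
$\eta$. If also $b(n+1)\eta < s$, then Lemma \ref{order}(d) completes
the induction.

Taking $S = X$ and $A = E$ proves the proposition, with
$c_0 = M(n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{barrier}]
Choose $0 < \eta < \min(\eta_0,\eps/c_0)$. The function
$(f_y + g_y)/2$ is $2\rho$-Lipschitz, and
$(g_y - f_y)/2 = \rho\max(\rho - |x-y|,0)$. These two functions can be
approximated uniformly by the functions $m$ and $w$ of a Whitney lens
whose reduced microsupport lies in $B(6\rho)$. They depend continuously
on $y$ in the uniform norm. So there is a finite list of Whitney lenses
$F_i$ and indices $\alpha_i$ with the following property. For each
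$\alpha$ and each $|y| \le \rho$ there is an $i$ with
$\alpha_i = \alpha$ such that the two functions defining $F_i$ are
within $\eta/8$ of $f_y$ and $g_y$.

Since $X$ is connected, we can add finitely many Whitney sheaves to the
list whose spheres form chains joining the given spheres, with
transverse crossings. Move each sphere by a small generic translation
in its chart. By Sard's theorem the union then has only transverse
double points, and it is still connected. A small translation of a
Whitney lens is again a Whitney lens, with defining functions that can
be chosen uniformly close to the original ones. So the approximation
property persists with $\eta/4$ in place of $\eta/8$.

Let $L$ be given by Proposition \ref{desing} with $\delta = \eta/2$.
Fix any presentation and any $E \in \D$ with shadow in
$\ol B(\rho) \times (X \setminus L)$. By \eqref{close} and Lemma
\ref{order}(c), for each $\alpha$ and $y$ there is an $i$ such that
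$$ o(\Gamma_y \boxtimes_\alpha R,E) \le
o(F_i \boxtimes_\alpha R,E) + \eta/2 \le \eta $$
for all $R \in \T_\alpha$. Proposition \ref{detect} gives
$o(E) \le c_0\eta < \eps$.
\end{proof}

\section{Non-displaceability of barriers}

In this section we prove Theorems \ref{main} and \ref{fine}. Surfaces
were treated in Example \ref{surface}, so we assume $n \ge 2$. Let
$U \subset X$ be a non-empty open set. By Proposition \ref{exist} we can
fix a presentation and an object $E \in \D$ with
$$ \sh(E) \subset B(\rho) \times U, \qquad o(E) > 0 . $$
The number $o(E)$ is finite by Lemma \ref{sep}. Choose $\eps > 0$ with
$2\eps < o(E)$.

\begin{lemma} \label{meet}
Every $\eps$-barrier meets $U$, and any two $\eps$-barriers meet each
other.
\end{lemma}

\begin{proof}
A barrier disjoint from $U$ would force $o(E) \le \eps$. Suppose that
$S_0$ and $S_1$ are disjoint $\eps$-barriers. Choose a smooth function
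$H : X \to [0,1]$ equal to $0$ near $S_0$ and to $1$ near $S_1$, and
let $s > o(E)$. By Lemma \ref{cutX} the fiber of
$\tau_s : E \to T_s E$ is an extension of two objects, with shadows in
$\ol B(\rho) \times (X \setminus S_0)$ and
$\ol B(\rho) \times (X \setminus S_1)$. Each has torsion order at most
$\eps$, so the fiber has torsion order at most $2\eps$. But
$\tau_s = 0$ on $E$, so $E$ is a summand of the fiber. This contradicts
$o(E) > 2\eps$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{fine}]
Let $L$ be a Lagrangian $\eps$-barrier given by Theorem \ref{barrier},
orientable if $n$ is odd. Let $\phi$ be any symplectomorphism of $X$.
Then $\phi(L)$ and $\phi^{-1}(L)$ are $\eps$-barriers. By Lemma
\ref{meet}, $\phi(L)$ meets $L$ and $\phi^{-1}(L)$ meets $U$.
\end{proof}

\section{Relationship to Floer cohomology}

We end with a heuristic translation of Section \ref{localsec} into
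Floer theory. Nothing in this section is used above.

The Floer complex of the zero section and the graph of $dh$ is the
Morse complex of $h$. The seven surgeries correspond, as in \cite{pw},
to a bounding cochain with two components. One is the sum of the three
saddles, viewed as a morphism from the first sheet to the second. The
other is the sum of the four minima, viewed as a morphism in the
opposite direction. Each component is a coboundary, so to first order
the cochain is gauge equivalent to zero. At second order the gauge
transformation produces a multiple of the point class on each sheet.
Step 1 of Lemma \ref{trivial} is the vanishing of this multiple, and
Step 2 says that the higher terms vanish for reasons of degree. One
therefore expects the original spheres to be summands of objects
supported on $L$ in a suitable Fukaya category with local systems of
infinite rank. We have not proved such a statement.

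Two questions remain. For even $n$, a loop through a cylinder at a
saddle and a cylinder at a minimum reverses orientation, by Lemma
\ref{neck}. We do not know whether an orientable non-displaceable
Lagrangian always exists in these dimensions. Also, Theorem \ref{fine}
concerns the images of a fixed open set under global
symplectomorphisms. We do not know whether the complements of our
Lagrangians have small Gromov width when $X$ contains knotted
symplectic balls.

\end{document}
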